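\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\subjclass[2020]{35J60, 35J92, 35R06, 31C45}
\keywords{Hessian measures, $p$-Laplacian, renormalized solutions, envelopes}

\begin{document}

\title[Uniqueness with arbitrary measure data]{Uniqueness for Hessian and $p$-Laplace equations with arbitrary measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}
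\maketitle

\begin{abstract}
We prove uniqueness in the Dirichlet problem for the real $k$-Hessian equation and for the $p$-Laplace equation when the datum is an arbitrary measure, which may charge sets of capacity zero. For the $p$-Laplacian the measure may change sign and the solutions are renormalized. This answers a question of Trudinger and Wang and, for homogeneous operators, one of Dal Maso, Murat, Orsina and Prignet.
\end{abstract}

\section{Introduction}

Let $\Omega$ be a domain of $\R^n$, $n\ge2$, and let $1\le k\le n$. We write $\sigma_k(A)$ for the $k$-th elementary symmetric function of the eigenvalues of a symmetric matrix $A$, and $\Gamma_k$ for the closed cone $\{\sigma_1\ge0,\dots,\sigma_k\ge0\}$. A subharmonic function $u$ is $k$-convex if the distribution $D^2u$ takes its values in $\Gamma_k$.

Trudinger and Wang \cite{TW99} extended $\sigma_k(D^2u)$ to a Radon measure $\mu_k[u]$ for all such functions and solved the Dirichlet problem $\mu_k[u]=\mu$. When $k\le n/2$ the solutions may have poles, and $\mu$ may charge sets of capacity zero. Uniqueness was obtained in \cite{TW02} for measures vanishing on these sets and for combinations of Dirac masses. To our knowledge the general case has remained open (see also \cite{Wan09}). Our first result settles it. It applies more generally to $\mu_\omega[u]=\sigma_k(\omega+D^2u)$, where $\omega$ is a smooth field of symmetric matrices.

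\begin{thmA}[Theorem \ref{thm:hess}]
Let $u,v$ be $(\omega,k)$-convex in $\Omega$, with $\mu_\omega[u]\le\mu_\omega[v]$. Then $u\ge v$ in each of the following cases:
\begin{itemize}
\item[(i)] $\Omega$ is bounded and, for every $\ep>0$, $u\ge v-\ep$ outside a compact subset of $\Omega$;
\item[(ii)] $\Omega=\R^n$, $k<n/2$, $\omega=0$, $v\le0$ and $\sup u=0$.
\end{itemize}
\end{thmA}

We then consider the problem
\begin{equation}\label{eq:plap}
-\dv\A(x,\nabla u)=\mu\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\end{equation}
whose model is $\A(x,\xi)=|\xi|^{p-2}\xi$, with $1<p\le n$. We assume that $\A$ is measurable in $x$ and that, for some $\alpha>0$ and all $t\in\R\setminus\{0\}$,
\begin{equation}\label{eq:struct}
\begin{gathered}
\A(x,t\xi)=|t|^{p-2}t\,\A(x,\xi),\\
|\A(x,\xi)-\A(x,\eta)|\le\alpha^{-1}(|\xi|+|\eta|)^{p-2}|\xi-\eta|,\\
\M(\xi,\eta):=(\A(x,\xi)-\A(x,\eta))\cdot(\xi-\eta)\ge\alpha(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2 .
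\end{gathered}
\end{equation}
Dal Maso, Murat, Orsina and Prignet \cite{DMOP} constructed renormalized solutions for every finite signed measure and left their uniqueness open. It is known for measures vanishing on sets of $p$-capacity zero \cite{B6,BGO,KX}, for linear operators, for the $n$-Laplacian \cite{GIS,DHM}, for the $p$-Laplacian with a Dirac mass \cite{KV}, and for two solutions whose difference is bounded \cite{DMOP}.

\begin{thmB}[Theorem \ref{thm:ren}]
Let $\Omega$ be bounded and let $\A$ satisfy \eqref{eq:struct}. For every finite signed measure $\mu$, the renormalized solution of \eqref{eq:plap} is unique.
\end{thmB}

The homogeneity of $\A$ is used in an essential way, and we do not treat general Leray--Lions operators.

We take our strategy from the comparison principle of Salouf \cite{Sal} for the complex Monge-Amp\`ere operator, itself inspired by \cite{LN}. One first replaces $v$ by $\max(u,v)$, using Demailly's inequality. One then shows that the envelope $P(u-v)$ has zero measure, because this measure lives on the contact set. The argument of \cite{Sal} requires a measure that vanishes on pluripolar sets, and in $\mathbb C^n$ this cannot be avoided. Indeed, on the bidisc the functions
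$$\max(2\log|z_1|,\tfrac12\log|z_2|)\quad\text{and}\quad\max(\tfrac12\log|z_1|,2\log|z_2|)$$
have the same boundary values and the same Monge-Amp\`ere measure, while their maximum has only a quarter of this mass. Our main tool says that no such loss occurs in the real setting. Below, $\mu[u]$ stands for $\mu_k[u]$ or for $\dv\A(x,\nabla u)$.

\begin{thmC}[Theorem \ref{thm:max}]
Let $u,v$ be both $k$-convex or both $\A$-subharmonic, and let $Z=\{u+v=-\infty\}$. Then
$$\mu[\max(u,v)]\ge\one_Z\min(\mu[u],\mu[v]).$$
\end{thmC}

Here is the idea of the proof. The variation of $u/v$ is controlled by a locally finite measure that does not charge $Z$. By differentiation of measures, $u/v$ is therefore nearly constant on small balls centred at a typical pole. For Hessian measures this step needs a new Liouville theorem. Thus, for all $\lambda$ but one, $\max(u,\lambda v)$ equals $u$ or $\lambda v$ on most of such a ball. Wolff's potential estimate provides radii at which this is enough to identify the density of $\mu[\max(u,\lambda v)]$.

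Section \ref{sec:prel} collects the potential theory that we need. Section \ref{sec:quot} studies the quotient $u/v$, and Section \ref{sec:max} contains the proof of Theorem C. Theorems A and B are proved in Sections \ref{sec:hess} and \ref{sec:ren}. In all that follows $B_r=B(0,r)$, and a cutoff is a function $\zeta\in C_c^\infty$ with $0\le\zeta\le1$.

\section{Preliminaries}\label{sec:prel}
This section recalls known results and adapts some tools of \cite{Sal} to $k$-convex functions.

\subsection{Hessian measures}
By G\aa rding's theorem \cite{Gar}, $\Gamma_k$ is a convex cone containing the non-negative matrices, and the polarization of $\sigma_l$ is non-negative on $\Gamma_k$ for $l\le k$. Let $N_l(A)$ be the gradient of $\sigma_{l+1}$ at $A$. For $A\in\Gamma_k$, $l<k$ and $|e|=1$ we have
$$N_l(A)\ge0,\qquad \tr N_l(A)=(n-l)\sigma_l(A),\qquad N_l(A)e\cdot e=\sigma_l(A|_{e^\perp}).$$
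The field $N_l(D^2u)$ is divergence free for every smooth $u$. The mollifications $u^\ep$ of a $k$-convex function are $k$-convex and decrease to $u$. If $k>n/2$, then $u$ is continuous. We use the following results of \cite{TW99}.
\begin{itemize}
\item[(H1)] If $k$-convex functions $u_j$ tend to $u$ in $L^1_{loc}$, then $\mu_k[u_j]\to\mu_k[u]$ weakly.
\item[(H2)] If $u\le0$ is smooth and $k$-convex in $B_{2R}$, then
$$\int_{B_R}|\nabla u|^q\sigma_l(D^2u)\le CR^{n-2l-q}\Big(R^{-n}\int_{B_{2R}}|u|\Big)^{q+l}$$
for $q=0$, $l\le k$, and for $l<k$, $0\le q<n(k-l)/(n-k)$.
\end{itemize}
We also use the Bedford--Taylor theory of bounded functions. See \cite{TW02}, or apply the complex theory \cite{Blo,Lu} to $\phi(\operatorname{Re}z)$. Every $k$-convex function is quasi-continuous for the Hessian capacity, and its poles form a set of capacity zero. For locally bounded $k$-convex functions $\phi,\phi'$ the following hold.
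\begin{itemize}
\item[(H3)] $\mu_k[\phi]$ vanishes on sets of capacity zero, and $\mu_k[\max(\phi,\phi')]=\mu_k[\phi]$ on $\{\phi>\phi'\}$.
\item[(H4)] If $\phi_j\searrow\phi$ and $g$ is bounded and quasi-continuous, then $g\mu_k[\phi_j]\to g\mu_k[\phi]$ weakly.
\item[(H5)] If $\phi,\phi'$ are defined in a ball and tend to $0$ at its boundary, then $\mu_k[\phi'](\{\phi<\phi'\})\le\mu_k[\phi](\{\phi<\phi'\})$.
\item[(H6)] For a ball $B\Subset\Omega$ there is a $k$-convex $\hat\phi\ge\phi$, equal to $\phi$ off $\bar B$, with $\mu_k[\hat\phi]=0$ in $B$.
\end{itemize}

\begin{lemma}\label{lem:int}
Let $0\le l<k\le n/2$ and $b=k-l+k/n$. If $u,\phi\le0$ are smooth and $k$-convex in $\Omega$ and $K\Subset\Omega$, then
$$\int_K(|u|+|\nabla u|)^b\,\sigma_l(D^2\phi)\le C,$$
where $C$ depends on $u,\phi$ only through a bound for their $L^1$ norms.
\end{lemma}
\begin{proof}
We have $u=(\phi+2u)-(\phi+u)$ and $\sigma_l(D^2\phi)\le\sigma_l(D^2(\phi+iu))$ for $i=1,2$, so we may assume $\phi=u$. The gradient term is covered by (H2). For the other term we use induction on $l$. The case $l=0$ follows from Poincar\'e's inequality. If $l\ge1$, then $l\sigma_l=\dv(N_{l-1}\nabla u)$, and an integration by parts gives
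$$\int\zeta|u|^b\sigma_l\le C\int_{\operatorname{supp}\zeta}(|u|+|\nabla u|)^{b+1}\sigma_{l-1}.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:loc}
For all $k$-convex $u,v$ we have $\mu_k[\max(u,v)]=\mu_k[u]$ on $\{u>v\}$.
\end{lemma}
\begin{proof}
We may assume $k\le n/2$ and $u\le0$. Put $u_L=\max(u,-L)$. In view of (H3), it is enough to show that $\mu_k[u]=\mu_k[u_L]$ on $\{u>-L\}$. By (H3) the measures $\one_{\{u>-L\}}\mu_k[u_L]$ increase to a measure $\nu$ that agrees with $\mu_k[u_L]$ on $\{u>-L\}$. By (H1), $\nu\le\mu_k[u]$. It remains to prove $\int\zeta e^u\,d\mu_k[u]\le\int\zeta e^u\,d\nu$ for every cutoff $\zeta$.

Let $\chi$ be smooth and convex, equal to the identity on $[-L,\infty)$ and constant on $(-\infty,-L-1]$. Set $\phi=u^\ep$, $w=\chi(\phi)-\phi\ge0$ and $g=\exp(u^\delta)$. Then $\sigma_k(D^2\chi(\phi))-\sigma_k(D^2\phi)=S:D^2w$, where $S=\int_0^1N_{k-1}(D^2\phi+tD^2w)\,dt$ is divergence free and $S:D^2g\ge0$. Hence
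$$\int\zeta g\,S:D^2w=\int\zeta w\,S:D^2g-\int g\,(2S\nabla\zeta\cdot\nabla w+w\,S:D^2\zeta)\ge-CL^{-k/n}.$$
The last inequality follows from Lemma \ref{lem:int}, since $w+|\nabla w|\le(|\phi|+|\nabla\phi|)\one_{\{\phi<-L\}}$. Letting $\ep\to0$ and then $\delta\to0$, we get
$$\int\zeta e^u\,d\mu_k[u]\le\int\zeta e^u\,d\mu_k[\chi(u)]+CL^{-k/n}\le\int\zeta e^u\,d\nu+Ce^{-L}+CL^{-k/n},$$
because $\mu_k[\chi(u)]=\nu$ on $\{u>-L\}$. Now let $L\to\infty$.
\end{proof}

\subsection{The operator $\mu_\omega$}
Locally, choose $\rho=C|x|^2$ with $D^2\rho\ge\omega$. We call $u$ $(\omega,k)$-convex if $u+\rho$ is subharmonic and $\omega+D^2u$ takes its values in $\Gamma_k$. This class is stable under maxima. As in \cite[Section 4]{Sal}, write $D^2\rho-\omega$ as a combination of constant non-negative matrices with smooth coefficients. Polarization then gives, for smooth $u$,
$$\sigma_k(\omega+D^2u)=\sum_i c_i\,\mu_k[t_i(u+\rho)+q_i],$$
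where the $c_i$ are smooth, $t_i\ge0$, and the $q_i$ are convex quadratic polynomials. The right hand side defines $\mu_\omega[u]$ in general, and $\mu_\omega$ inherits (H1) and Lemma \ref{lem:loc}.

The functions $u^\ep+o(1)|x|^2$ are $(\omega,k)$-convex. So $\mu_\omega[u]$ is positive and independent of the choices, and for $k$-convex $h$ G\aa rding's theorem yields
\begin{equation}\label{eq:super}
\mu_\omega[u+h]\ge\mu_\omega[u]+\mu_k[h],\qquad 0\le\mu_k[u+\rho]-\mu_\omega[u]\le C\sum_{l<k}\mu_l[u+\rho].
\end{equation}

\begin{corollary}\label{cor:dem}
Let $u,v,\phi$ be $(\omega,k)$-convex and $Z=\{u+v=-\infty\}$. Then
\begin{itemize}
\item[(a)] $\one_Z\mu_\omega[\phi]=\one_Z\mu_k[\phi+\rho]$;
\item[(b)] $\mu_\omega[\max(u,v)]\ge\one_{\{u>v\}}\mu_\omega[u]+\one_{\{u\le v\}\setminus Z}\,\mu_\omega[v]$.
\end{itemize}
\end{corollary}
\begin{proof}
If $Z\ne\emptyset$, Lemma \ref{lem:int} and mollification show that $u+v$ is locally integrable for $\mu_l[\phi+\rho]$ when $l<k$. So (a) follows from \eqref{eq:super}. For (b), apply Lemma \ref{lem:loc} to $\max(u,v+\ep)$ and let $\ep\searrow0$.
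\end{proof}

\subsection{Envelopes}
For a bounded function $f\le0$, let $P(f)$ be the largest $k$-convex function that is $\le f$ almost everywhere. It exists by Choquet's lemma. The next statement and its proof are adapted from \cite[Theorem 2.4]{Sal}.

\begin{lemma}\label{lem:env}
If $f$ is quasi-continuous, then $\mu_k[P(f)]$ is carried by $\{P(f)\ge f\}$.
\end{lemma}
\begin{proof}
Choose open sets $O_j$, decreasing to a Lebesgue null set, such that the restriction of $f$ to $\Omega\setminus O_j$ is continuous. Let $f_j=0$ on $O_j$ and $f_j=f$ elsewhere. Then $f_j$ is lower semicontinuous and $h_j=P(f_j)$ decreases to $P(f)$. The set $\{h_j<f_j\}$ is open, and (H6) on small balls shows that $\mu_k[h_j]$ vanishes there. Thus $(f-h_i)_+\,\mu_k[h_j]=0$ for $j\ge i$. Let $j\to\infty$, using (H4), and then $i\to\infty$.
\end{proof}

\subsection{$\A$-subharmonic functions and Wolff potentials}
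We drop $x$ from the notation for $\A$. The conditions \eqref{eq:struct} are invariant under translations and dilations. Treating separately the case where $|\xi-\eta|/(|\xi|+|\eta|)$ is small, one finds that for every $\ep>0$
\begin{equation}\label{eq:mono}
|\xi-\eta|^p+|\A(\xi)-\A(\eta)|^{p'}\le\ep|\xi|^p+C_\ep\M(\xi,\eta).
\end{equation}
We refer to \cite{HKM,KM} for $\A$-superharmonic functions. Their truncations are supersolutions in $W^{1,p}_{loc}$, which defines their gradient and their Riesz measure. If $U>0$ is $\A$-superharmonic in $B_8$, then for some $q>1$
\begin{equation}\label{eq:grad}
\big\||\nabla U|^{p-1}\big\|_{L^q(B_3)}\le C\big(\inf_{B_4}U\big)^{p-1},\qquad\int_{B_4}|\nabla\log U|^p\le C,
\end{equation}
with $C=C(n,p,\alpha)$.

In Sections \ref{sec:quot} and \ref{sec:max} we treat the two theories together. We set $(\kappa,\beta)=(k,n-2k)$ for $k$-convex functions with $k\le n/2$, and $(\kappa,\beta)=(p-1,n-p)$ for $\A$-subharmonic functions. Thus $\mu[\lambda u]=\lambda^\kappa\mu[u]$ for $\lambda>0$, and $0\le\beta<n-1$. Put
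$$W(x,R)=\int_0^R\big(t^{-\beta}\mu[u](B(x,t))\big)^{1/\kappa}\,\frac{dt}t.$$
By the theorems of Labutin \cite{Lab} and Kilpel\"ainen--Mal\'y \cite{KM}, if $u\le0$ in $B(x,3R)$ then
\begin{equation}\label{eq:wolff}
C^{-1}W(x,R/8)\le-u(x)\le C\Big(W(x,2R)-\sup_{B(x,R)}u\Big).
\end{equation}

\section{The quotient of two functions near their poles}\label{sec:quot}
Here $u,v\le-1$ are both $k$-convex or both $\A$-subharmonic, and
$$s=u+v,\qquad\theta=u/s\in(0,1),\qquad\tau=\mu[u]+\mu[v],\qquad Z=\{s=-\infty\}.$$
The aim of the section is the following result.

\begin{prop}\label{prop:quot}
For $\tau$-almost every $x\in Z$, every sequence $r_j\to0$ has a subsequence along which $y\mapsto\theta(x+r_jy)$ converges in measure on $B_4$ to a constant.
\end{prop}

In both cases we construct a Radon measure $\delta$ with $\delta(Z)=0$. Besicovitch's differentiation theorem then gives
\begin{equation}\label{eq:bes}
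\delta(B(x,r))=o\big(\tau(B(x,r))\big)\quad\text{for $\tau$-almost every }x\in Z .
\end{equation}

\subsection{The case of $\A$-subharmonic functions}
We use test functions that depend on the quotient, in the spirit of \cite{DS}. Put $U=-u$, $V=-v$, and
$$X=\theta(1-\theta)\nabla\log U,\qquad Y=\theta(1-\theta)\nabla\log V,\qquad \delta=|s|^{p-1}\M(X,Y).$$
Note that $\nabla\theta=X-Y$. We claim that $\delta\in L^1_{loc}$.

Assume first that $U,V$ are bounded. Let $z=U/V$ and
$$g_1(z)=\int_z^\infty\frac{dt}{(1+t)^{p+1}},\qquad g_2(z)=\int_0^z\frac{t^{p-1}\,dt}{(1+t)^{p+1}} .$$
Both functions take values in $[0,1]$, and homogeneity gives
$$\A(\nabla U)\cdot\nabla g_1+\A(\nabla V)\cdot\nabla g_2=-\frac{(\A(\nabla U)-\A(z\nabla V))\cdot\nabla z}{(1+z)^{p+1}}=-\delta .$$
Testing the supersolutions $U$ and $V$ with $\zeta g_1$ and $\zeta g_2$, we obtain
$$\int\zeta\delta\le\int(|\A(\nabla U)|+|\A(\nabla V)|)\,|\nabla\zeta| .$$
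The general case follows by truncation and Fatou's lemma. Since $Z$ is Lebesgue null, \eqref{eq:bes} holds for $\delta\,dx$.

Let $x$ satisfy \eqref{eq:bes} and put $B=B(x,4r)$. The lower bound in \eqref{eq:wolff} gives $\tau(B)\le Cr^{n-p}\inf_B|s|^{p-1}$. By \eqref{eq:mono} and \eqref{eq:grad},
$$r^{p-n}\int_B|\nabla\theta|^p\le C\ep+C_\ep\,\frac{\delta(B)}{\tau(B)} .$$
The left hand side therefore tends to $0$ with $r$. Poincar\'e's inequality proves Proposition \ref{prop:quot} in this case.

\subsection{A Liouville theorem for $k$-convex functions}
For smooth negative $k$-convex functions $u,v$ and $1\le l\le k$, we set
$$D_l=|s|\,N_{l-1}(D^2s)\nabla\theta\cdot\nabla\theta,\qquad f=-\tfrac12\theta^2s,\qquad\psi=2s+f .$$
A direct computation gives
\begin{equation}\label{eq:f}
D^2f=\tfrac12\theta^2D^2s-\theta D^2u+|s|\,\nabla\theta\otimes\nabla\theta .
\end{equation}
Thus $D^2\psi-D^2s-|s|\nabla\theta\otimes\nabla\theta$ is a positive combination of $D^2u$ and $D^2v$. It follows that $\psi$ is $k$-convex, and
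\begin{equation}\label{eq:psi}
2s\le\psi\le0,\qquad 0\le D_l\le\sigma_l(D^2\psi).
\end{equation}
The quantity $D_k$ may vanish where $\nabla\theta\neq0$, since $N_{k-1}$ can degenerate. The next lemma shows that degeneracy forces $D^2s$ to be almost non-negative on $\nabla\theta^\perp$.

\begin{lemma}\label{lem:alg}
Let $l\ge3$, $A\in\Gamma_l$, $|e|=1$ and $A'=A|_{e^\perp}$. Every eigenvalue of $N_{l-2}(A')$ is at most
$$\sigma_{l-2}(A')+C\,\sigma_{l-3}(A)^{1/2}\big(\sigma_{l-1}(A')\,\sigma_{l-1}(A)\big)^{1/4}.$$
\end{lemma}
\begin{proof}
Let $a_1\ge\dots\ge a_{n-1}$ be the eigenvalues of $A'\in\Gamma_{l-1}$ and put $\pi_j=a_1\cdots a_j$. We use the standard properties of the cone (see \cite{Wan09}): $a_{l-1}\ge0$, $|a_i|\le Ca_{l-1}$ for $i\ge l-1$, $\sigma_{l-3}(a|i)\ge0$, and $\pi_{l-3}\le\sigma_{l-3}(A')\le C\sigma_{l-3}(A)$. Here $(a|i)$ means that $a_i$ is omitted. The eigenvalues of $N_{l-2}(A')$ are $\sigma_{l-2}(A')-a_i\sigma_{l-3}(a|i)$, and
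$$-a_i\sigma_{l-3}(a|i)\le C\pi_{l-3}\,a_{l-1}\le C(\pi_{l-3}\,\pi_{l-1})^{1/2}.$$
So it suffices to show that $\pi_{l-1}\le C(\sigma_{l-1}(A')\sigma_{l-1}(A))^{1/2}$.

Work in a basis where $A=\operatorname{diag}(\lambda)$. Let $\Pi\subset e^\perp$ be the span of the first $l-1$ eigenvectors of $A'$, with normalized Pl\"ucker coordinates $\xi_I$. The Cauchy--Binet formula gives $\pi_{l-1}=\sum_I\xi_I^2\prod_{j\in I}\lambda_j$. Now $|\xi_I|$ is the Jacobian of the orthogonal projection $\R^I\to\Pi$. This map is a contraction, and it sends the component $e_I$ of $e$ to a vector of length at most $|e_I|(1-|e_I|^2)^{1/2}$. Hence $\xi_I^2\le\sum_{i\notin I}e_i^2$.

An inequality of Ko{\l}odziej and Nguyen \cite[Lemma 2.2]{KN} states that
$$\prod_{j\in I}|\lambda_j|\le C\big(\sigma_{l-1}(\lambda|i)\,\sigma_{l-1}(\lambda)\big)^{1/2}\qquad(\lambda\in\Gamma_l,\ |I|=l-1,\ i\notin I).$$
We conclude by Jensen's inequality, since $\sum_ie_i^2\sigma_{l-1}(\lambda|i)=\sigma_{l-1}(A')$.
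\end{proof}

\begin{theorem}\label{thm:liou}
Let $k\le n/2$. Let $u_j,v_j$ be smooth negative $k$-convex functions on $B_{R_j}$, $R_j\to\infty$, converging in $L^1_{loc}(\R^n)$ to $u_\infty,v_\infty$, with $s_\infty=u_\infty+v_\infty\not\equiv0$. Suppose that, for $l=k$,
\begin{equation}\label{eq:Dl}
\lim_{j\to\infty}\int_{B_R\cap\{s_j>-L\}}D_l(u_j,v_j)=0\quad\text{for all }R,L>0 .
\end{equation}
Then $u_\infty/s_\infty$ is constant.
\end{theorem}
\begin{proof}
We omit the index $j$. The sub-mean value inequality gives $s\le-c_R<0$ on $B_R$ for large $j$. The averages of $|s_\infty|$ over $B_R$ decrease with $R$, so (H2) and \eqref{eq:psi} give
\begin{equation}\label{eq:growth}
\limsup_j\int_{B_R}D_l\le CR^{n-2l}\qquad(R\ge1,\ 1\le l\le k).
\end{equation}
Suppose that \eqref{eq:Dl} holds for some $l$. If $G\ge0$ is bounded in $L^1_{loc}$, $b>0$ and $0<\gamma<1$, then
\begin{equation}\label{eq:small}
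|s|^{-b}D_l^{\gamma}\,G^{1-\gamma}\to0\quad\text{in }L^1_{loc}.
\end{equation}
Indeed, by H\"older's inequality the set $\{s>-L\}$ contributes $o(1)$, and its complement contributes $O(L^{-b})$. For $l=1$ this gives $|\nabla\theta|=(D_1/|s|)^{1/2}\to0$ in $L^1_{loc}$, which proves the theorem. It is therefore enough to pass from $l$ to $l-1$ in \eqref{eq:Dl}, for $2\le l\le k$.

Put $A=D^2s$ and $Q(X)=\frac d{dt}N_{l-1}(A+tX)|_{t=0}$. The field $Q(D^2\phi)$ is divergence free for every smooth $\phi$, and $0\le Q(D^2u)\le Q(A)=(l-1)N_{l-1}(A)$. We consider the tensor
$$H=Q(|s|\,\nabla\theta\otimes\nabla\theta).$$
By \eqref{eq:f}, $\dv H=(Q(D^2u)-\theta Q(A))\nabla\theta$. The Cauchy--Schwarz inequality gives
$$|\dv H|\le C|s|^{-1/2}D_l^{1/2}\sigma_{l-1}(A)^{1/2},$$
so $\dv H\to0$ in $L^1_{loc}$ by \eqref{eq:small}.

Where $\nabla\theta\ne0$, let $A'$ be the restriction of $A$ to $\nabla\theta^\perp$ and put $a=|s||\nabla\theta|^2$. Then $D_l=a\sigma_{l-1}(A')$, and $H$ is $aN_{l-2}(A')$ extended by zero in the direction of $\nabla\theta$. With $m=n-l+1$ we thus have
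$$\tr H=mD_{l-1},\qquad H\le(D_{l-1}+E)\,\mathrm{Id},$$
where $E=0$ if $l=2$. If $l\ge3$, Lemma \ref{lem:alg} and the bound $a\le C(|\nabla u|+|\nabla v|)^2/|s|$ allow us to take
$$E=C|s|^{-3/4}D_l^{1/4}G^{3/4},\qquad G=(|\nabla u|+|\nabla v|)^3\sigma_{l-3}(A)+\sigma_{l-1}(A).$$
By Lemma \ref{lem:int} and (H2), $G$ is bounded in $L^1_{loc}$. Hence $E\to0$ in $L^1_{loc}$.

We now argue as in the monotonicity formula for stationary varifolds. Let $\varphi(r)$, $r=|y|$, be smooth, non-increasing and compactly supported. Then
$$H:D(\varphi y)\ge(m\varphi+r\varphi')D_{l-1}-r|\varphi'|E,$$
and the integral of the left hand side tends to $0$. Take $\varphi=(1+r^2)^{-m/2}\eta(r/R)$, where $\eta$ decreases from $1$ to $0$ on $[1,2]$. By \eqref{eq:growth},
$$\limsup_j\int_{B_R}\frac{D_{l-1}}{(1+r^2)^{1+m/2}}\le CR^{-m}\limsup_j\int_{B_{2R}}D_{l-1}\le CR^{1-l}.$$
The left hand side increases with $R$, and the right hand side tends to $0$. Thus $D_{l-1}\to0$ in $L^1_{loc}$.
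\end{proof}

\subsection{The case of $k$-convex functions}
We return to the functions $u,v$ of Proposition \ref{prop:quot}. The functions $\psi_\ep$ associated with $(u^\ep,v^\ep)$ converge in $L^1_{loc}$ to a $k$-convex function $\psi$. Choose a sequence $\ep\to0$ along which $\one_{\{s^\ep>-L\}}D_k(u^\ep,v^\ep)\,dx$ has a weak limit $\delta_L$ for every $L\in\mathbb N$. By \eqref{eq:psi} and (H1),
$$\delta_L\le\mu_k[\psi]\quad\text{and}\quad\delta_L\le\mu_k[\max(\psi,-2L)].$$
The increasing limit $\delta$ of the $\delta_L$ is therefore a Radon measure, and $\delta(Z)=0$ by (H3).

Let $x$ satisfy \eqref{eq:bes}, and put $m_j=-\sup_{B(x,r_j)}s$. Along a subsequence, $u(x+r_j\,\cdot)/m_j$ and $v(x+r_j\,\cdot)/m_j$ converge in $L^1_{loc}(\R^n)$ to functions $u_\infty,v_\infty$ whose sum is $\le-1$ on $B_1$. By (H2), $\tau(B(x,Rr_j))\le C_Rm_j^kr_j^\beta$. Hence
$$\delta(B(x,Rr_j))=o(m_j^kr_j^\beta)\quad\text{for every }R .$$
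The measure $D_k\,dx$ scales like $\mu_k$. So if we pick $\ep_j$ in our sequence tending to $0$ fast enough, the rescalings of $u^{\ep_j},v^{\ep_j}$ converge to $u_\infty,v_\infty$ and satisfy \eqref{eq:Dl} with $l=k$. By Theorem \ref{thm:liou}, $u_\infty/(u_\infty+v_\infty)$ is constant. This completes the proof of Proposition \ref{prop:quot}.

\section{The measure of a maximum on the polar set}\label{sec:max}
We keep the notation of Section \ref{sec:quot}. We first select radii at which the oscillations of $u$ and $v$ are controlled by their mass. For $x\in Z$, set
$$\Lambda(r)=\sup_{B(x,r)}u+\sup_{B(x,r)}v,\qquad e(r)=\big(r^{-\beta}\tau(B(x,r))\big)^{1/\kappa}.$$

\begin{lemma}\label{lem:scales}
There are $C_0>0$ and $r_j\to0$ such that $\Lambda(8r_j)-\Lambda(4r_j)<C_0\,e(r_j)$.
\end{lemma}
\begin{proof}
For $t\le r$, the average of $\tau(B(y,t))$ over $y\in B(x,r)$ is at most $(t/r)^n\tau(B(x,2r))$. Hence there is $y\in B(x,r)$ with
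$$\sum_{i\ge0}2^{i(n-1)}\tau(B(y,2^{-i}r))\le2\tau(B(x,2r)).$$
Since $\beta<n-1$, the radii $t\le r$ contribute at most $Ce(2r)$ to the Wolff potentials of $u$ and $v$ at $y$. For $t\ge r$ we have $B(y,t)\subset B(x,2t)$. So \eqref{eq:wolff} gives, for a fixed small $R$ and all $r\ll R$,
$$-\Lambda(r)\le-s(y)\le C_1+C_1\int_r^Re(t)\,\frac{dt}t .$$
Suppose that $2C_1e(t)\le\Lambda(8t)-\Lambda(4t)$ for all $t\le t_0$. Since $\Lambda$ is negative and non-decreasing,
$$\int_r^{t_0}(\Lambda(8t)-\Lambda(4t))\,\frac{dt}t\le-\Lambda(r)\log2 .$$
Then $\Lambda$ is bounded from below. This is impossible, because $\Lambda(r)\to s(x)=-\infty$.
\end{proof}

\begin{theorem}[Theorem C]\label{thm:max}
If $u,v$ are both $k$-convex or both $\A$-subharmonic, then $\mu[\max(u,v)]\ge\one_Z\min(\mu[u],\mu[v])$.
\end{theorem}
\begin{proof}
The statement is local, and it is empty for $k>n/2$. After subtracting a constant we may assume $u,v\le-1$. Let $\lambda_i\to1$ be distinct positive numbers and let $w_i=\max(u,\lambda_iv)$. For $\phi$ among $u,v,w_i$, let $f_\phi$ be the density with respect to $\tau$ of the absolutely continuous part of $\mu[\phi]$. At $\tau$-almost every $x\in Z$, Proposition \ref{prop:quot} applies and
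\begin{equation}\label{eq:leb}
\big|\mu[\phi]-f_\phi(x)\tau\big|(B(x,r))=o\big(\tau(B(x,r))\big)\quad\text{for all these }\phi .
\end{equation}
Fix such a point. Take the radii $r_j$ of Lemma \ref{lem:scales}, and pass to a subsequence so that $\theta(x+r_j\,\cdot)\to a$ in measure on $B_4$. We claim that
\begin{equation}\label{eq:alt}
f_{w_i}(x)\in\{f_u(x),\ \lambda_i^\kappa f_v(x)\}\quad\text{whenever }\lambda_i/(1+\lambda_i)\neq a .
\end{equation}

Fix such an index and write $\lambda=\lambda_i$, $w=w_i$. One of the sets $\{u>\lambda v\}$ and $\{u<\lambda v\}$ fills $B(x,4r_j)$ up to a set of relative measure $o(1)$. By symmetry we may assume that it is the first. Define
$$\tilde u_j(y)=\frac{u(x+r_jy)-\sup_{B(x,8r_j)}u}{e(r_j)} .$$
Define $\tilde v_j$ in the same way from $v$. Define $\tilde w_j$ from $w$, subtracting the same constant as for $u$. The functions $\tilde u_j,\tilde v_j$ are $\le0$ in $B_8$, and their suprema over $B_4$ are $\ge-C_0$. The measure $\tilde\tau_j=\mu[\tilde u_j]+\mu[\tilde v_j]$ is the rescaling of $\tau/\tau(B(x,r_j))$. So $\tilde\tau_j(B_1)=1$, and $\tilde\tau_j(B_2)\le C$ by (H2) or \eqref{eq:grad}.

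Let $\zeta$ be a cutoff in $B_2$ that equals $1$ on $B_1$. We show that
\begin{equation}\label{eq:diff}
\int\zeta\,d\mu[\tilde w_j]-\int\zeta\,d\mu[\tilde u_j]\to0 .
\end{equation}
For $\A$-subharmonic functions, the difference is bounded by the integral of $C(|\nabla\tilde u_j|+|\nabla\tilde v_j|)^{p-1}$ over $B_2\cap\{\tilde w_j\ne\tilde u_j\}$. The measure of this set tends to $0$, so \eqref{eq:diff} follows from \eqref{eq:grad}.

For $k$-convex functions, $\tilde u_j$ and $\tilde v_j$ are relatively compact in $L^1_{loc}(B_8)$. We have $\tilde w_j=\max(\tilde u_j,\lambda\tilde v_j+c_j)$ for some constants $c_j$. These are bounded from above, since $\lambda\tilde v_j+c_j\le0$ on most of $B_4$. Thus $\tilde u_j\le\tilde w_j\le C$ and $\tilde w_j-\tilde u_j\to0$ in $L^1(B_4)$. Now \eqref{eq:diff} follows from (H1).

By \eqref{eq:leb}, the difference in \eqref{eq:diff} equals $(f_w(x)-f_u(x))\int\zeta\,d\tilde\tau_j+o(1)$, and $\int\zeta\,d\tilde\tau_j\ge1$. Hence $f_w(x)=f_u(x)$, which proves \eqref{eq:alt}.

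Let $Z_i=\{x\in Z:f_{w_i}<\min(f_u,\lambda_i^\kappa f_v)\}$. By \eqref{eq:alt}, $\tau$-almost every point lies in at most one $Z_i$. So $\tau(Z_i\cap K)\to0$ for compact $K$, while
$$\mu[w_i]\ge\one_{Z\setminus Z_i}\min(\mu[u],\lambda_i^\kappa\mu[v]).$$
Finally $\mu[w_i]\to\mu[\max(u,v)]$ weakly, by (H1) or by dominated convergence of $\A(\nabla w_i)$. The theorem follows.
\end{proof}

\section{The comparison principle for Hessian measures}\label{sec:hess}
We can now run the envelope argument of \cite{Sal} with no assumption on the measures. The first step is a real version of \cite[Corollary 5.4]{Sal} that allows polar mass.

\begin{corollary}\label{cor:max}
If $u,v$ are $(\omega,k)$-convex, then
$$\mu_\omega[\max(u,v)]\ge\min(\mu_\omega[u],\mu_\omega[v]).$$
\end{corollary}
\begin{proof}
Off $Z$ this is Corollary \ref{cor:dem}(b). On $Z$ it follows from Corollary \ref{cor:dem}(a) and Theorem \ref{thm:max}, applied to $u+\rho$ and $v+\rho$.
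\end{proof}

\begin{theorem}[Theorem A]\label{thm:hess}
Let $u,v$ be $(\omega,k)$-convex with $\mu_\omega[u]\le\mu_\omega[v]$, and assume (i) or (ii). Then $u\ge v$.
\end{theorem}
\begin{proof}
In case (i) we replace $v$ by $v-\ep$, so that $u\ge v$ outside a compact set $K\subset\Omega$. Put
$$w=\max(u,v),\qquad u_t=\max(u,w-t),\qquad\nu_t=\mu_\omega[u_t]-\mu_\omega[u]\qquad(t>0).$$
Two applications of Corollary \ref{cor:max} give $\mu_\omega[w]\ge\mu_\omega[u]$ and $\nu_t\ge0$. Since $u_t\searrow u$, the measures $\nu_t$ tend weakly to $0$ as $t\to\infty$.

Let $f_t=u_t-w$ on $\{u>-\infty\}$, and let $f_t=0$ at all other points of $\R^n$. This function is quasi-continuous and $-t\le f_t\le0$. Let $h_t=P(f_t)$. In case (i) we take the envelope in a ball $B_R\Supset\Omega$, and in case (ii) we take it in $\R^n$. We claim that
\begin{equation}\label{eq:key}
\mu_k[h_t]\le\one_{\{f_t<0\}}\,\nu_t .
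\end{equation}

This is clear if $h_t\equiv0$. Otherwise $h_t<0$ everywhere, and by Lemma \ref{lem:env} the measure $\mu_k[h_t]$ is carried by $D=\{h_t\ge f_t\}\subset\{f_t<0\}$. The inequality $h_t+w\le u_t$ holds almost everywhere in $\Omega$, hence everywhere. On $D$ it is an equality between finite numbers. By \eqref{eq:super} and Corollary \ref{cor:dem}(b),
$$\one_D(\mu_k[h_t]+\mu_\omega[w])\le\one_D\,\mu_\omega[h_t+w]\le\one_D\,\mu_\omega[u_t].$$
Since $\mu_\omega[w]\ge\mu_\omega[u]$, this proves \eqref{eq:key}.

In case (i), $f_t$ vanishes off $K$. So $h_t$ lies above a multiple of $q=|x|^2-R^2$ and tends to $0$ on $\partial B_R$. By (H5) and \eqref{eq:key}, for every $\eta>0$,
$$|\{f_t<\eta q\}|\le|\{h_t<\eta q\}|\le C\eta^{-k}\nu_t(K)\longrightarrow0\qquad(t\to\infty).$$
As $f_t$ decreases to $u-w$ almost everywhere in $\Omega$, we get $u=w$.

In case (ii), $u\le f_t$, so $h_t$ decreases to a $k$-convex function $h$ with $u\le h\le0$. By \eqref{eq:key} and (H1), $\mu_k[h]=0$. Then \eqref{eq:wolff} gives $-h(x)\le-C\sup_{B(x,R)}u$, which tends to $0$ as $R\to\infty$. Hence $h=0$, and again $u=w$.
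\end{proof}

\section{Renormalized solutions}\label{sec:ren}
In this section $\Omega$ is bounded. We first prove Theorem B for positive measures, and then place any solution between two such solutions.

\subsection{Definition and known results}
A measure is diffuse if it vanishes on sets of $p$-capacity zero. We write $\mu=\mu_0+\mu_s^+-\mu_s^-$, where $\mu_0$ is diffuse and the $\mu_s^\pm$ are carried by a set of capacity zero. Let $T_t$ be the truncation at heights $\pm t$. Functions are identified with their quasi-continuous representatives.

Among the equivalent definitions of \cite{DMOP} we use the following. A function $u$, finite quasi-everywhere, is a renormalized solution of \eqref{eq:plap} if $T_tu\in W^{1,p}_0(\Omega)$ for all $t>0$, $|\nabla u|^{p-1}\in L^q(\Omega)$ for all $q<n/(n-1)$, and
\begin{equation}\label{eq:ren}
-\dv\A(\nabla T_tu)=\one_{\{|u|<t\}}\mu_0+\lambda_t^+-\lambda_t^-
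\end{equation}
against all test functions in $W_0^{1,p}\cap L^\infty$. Here the $\lambda_t^\pm$ are positive diffuse measures carried by $\{u=\pm t\}$, which converge narrowly to $\mu_s^\pm$ as $t\to\infty$. We need three facts, the first two from \cite{DMOP} and the third from \cite{KKT}.
\begin{itemize}
\item[(R1)] Renormalized solutions exist. The $L^q$ norms above are bounded in terms of $|\mu|(\Omega)$. For $t\ge0$, $L>0$ and bounded continuous $\varphi$,
$$\int_{\{t<|u|<t+L\}}|\nabla u|^p\le CL,\qquad\lim_{t\to\infty}\frac1t\int_{\{t<u<2t\}}\varphi\,\A(\nabla u)\cdot\nabla u=\int\varphi\,d\mu_s^+ .$$
\item[(R2)] Let $\mu\ge0$, and let positive measures $\lambda_j$ converge narrowly to $\mu_s^+$. Any solutions with data $\mu_0+\lambda_j$ have a subsequence converging almost everywhere, together with the gradients, to a solution with datum $\mu$.
\item[(R3)] If $\mu\ge0$, then $u$ has a non-negative $\A$-superharmonic representative with Riesz measure $\mu$, and $\mu_s^+$ is carried by $\{u=+\infty\}$.
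\end{itemize}

The next lemma is a standard argument of \cite{B6}.

\begin{lemma}\label{lem:grad}
If two renormalized solutions satisfy $\nabla u=\nabla v$ almost everywhere on $\{u>v\}$, then $u\le v$.
\end{lemma}
\begin{proof}
The function $z_t=T_1((T_tu-T_tv)_+)$ lies in $W^{1,p}_0$, and
$$|\nabla z_t|\le|\nabla u|\one_{\{t-1<|u|<t\}}+|\nabla v|\one_{\{t-1<|v|<t\}} .$$
By (R1) and H\"older's inequality, $\nabla z_t\to0$ in $L^1$. Hence $z_t\to0$ in $L^1$.
\end{proof}

\subsection{Positive measures}

\begin{prop}\label{prop:pos}
If $\mu\ge0$, then \eqref{eq:plap} has only one renormalized solution.
\end{prop}
\begin{proof}
Let $U,V$ be two solutions. Fix $L>0$, let $g(z)=T_L(z_+)/L$, and consider
$$F=(1-g(U-V))\A(\nabla U)+g(U-V)\A(\nabla V)=\frac1L\int_0^L\A\big(\nabla\min(U,V+c)\big)\,dc .$$
Apply Theorem \ref{thm:max} to $-U$ and $-V-c$. By (R3), $\nu=-\dv F$ is a positive measure and $\nu\ge\mu_s^+$.

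Define $F_t$ in the same way from $T_tU$ and $T_tV$. Let $\mu_t^U,\mu_t^V\ge0$ be the corresponding right hand sides of \eqref{eq:ren}, and put $g_t=g(T_tU-T_tV)\in W_0^{1,p}\cap L^\infty$. Testing \eqref{eq:ren} with $\zeta g_t$, we find that $\nu_t=-\dv F_t$ is given by
$$\nu_t=(1-g_t)\mu_t^U+g_t\mu_t^V+g'(T_tU-T_tV)\,\M(\nabla T_tU,\nabla T_tV)\,dx .$$
Testing with $g_t$ shows that $\nu_t(\Omega)=\mu_t^U(\Omega)$, which tends to $\mu(\Omega)$. Moreover $F_t\to F$ in $L^1$, and on $\{U<t,\,V<t\}$ we have $\nu_t=\mu_0+\gamma\,dx$, where $\gamma=g'(U-V)\M(\nabla U,\nabla V)$. Therefore
$$\nu(\Omega)\le\mu(\Omega)\quad\text{and}\quad\nu\ge\mu_0+\gamma\,dx .$$
The measures $\mu_0+\gamma\,dx$ and $\mu_s^+$ are mutually singular, so $\nu\ge\mu+\gamma\,dx$. This forces $\gamma=0$. Since $L$ is arbitrary, $\nabla U=\nabla V$ on $\{U>V\}$, and Lemma \ref{lem:grad} gives $U\le V$. We conclude by symmetry.
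\end{proof}

\subsection{Signed measures}
Let $U$ and $V$ be the solutions with data $\mu^+$ and $\mu^-$. By Proposition \ref{prop:pos} they depend only on $\mu$. Put $E_t=\{t<U<2t,\ V<2t\}$.

\begin{lemma}\label{lem:sand}
Every renormalized solution $u$ of \eqref{eq:plap} satisfies $-V\le u\le U$ and
$$\lim_{t\to\infty}\frac1t\int_{E_t}|\A(\nabla u)-\A(\nabla U)|\,|\nabla U|=0 .$$
\end{lemma}
\begin{proof}
Let $u_j=T_ju$, with the measures $\lambda_j^\pm$ of \eqref{eq:ren}. Let $U_j$ be the solution with the diffuse datum $\mu_0^++\lambda_j^+$. By (R2) and Proposition \ref{prop:pos}, we may assume that $U_j\to U$ and $\nabla U_j\to\nabla U$ almost everywhere. By (R1), $\A(\nabla U_j)\to\A(\nabla U)$ in $L^1$.

Let $t\to\infty$ in the equation \eqref{eq:ren} for $U_j$, and subtract the equation for $u_j$. For every $\varphi\in W^{1,p}_0\cap L^\infty$ such that $\A(\nabla U_j)\cdot\nabla\varphi\in L^1$, we get
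$$\int(\A(\nabla U_j)-\A(\nabla u_j))\cdot\nabla\varphi=\int\varphi\,d\nu_j,$$
where $\nu_j=\one_{\{|u|\ge j\}}\mu_0^++\one_{\{|u|<j\}}\mu_0^-+\lambda_j^-$. These measures are positive and converge narrowly to $\mu^-$.

The choice $\varphi=(u_j-U_j)_+$ gives $u_j\le U_j$. Hence $u\le U$, and $-u\le V$ by symmetry. Next take $\varphi=\zeta\,T_{4t}(U_j-u_j)$, with $\zeta$ a cutoff, and let $j\to\infty$. Fatou's lemma gives
\begin{multline*}
\frac1t\int_{\{U-u<4t\}}\zeta\,\M(\nabla U,\nabla u)\\
\le4\int\zeta\,d\mu^-+\int|\A(\nabla U)-\A(\nabla u)|\,|\nabla\zeta|\,T_4\Big(\frac{U-u}t\Big).
\end{multline*}
The last integral tends to $0$ as $t\to\infty$.

On $E_t$ we have $|u|<2t$ and $U-u<4t$. In particular $\int_{E_t}(|\nabla u|^p+|\nabla U|^p)\le Ct$. Split the integral in the statement according to $1=\zeta+(1-\zeta)$. By H\"older's inequality, \eqref{eq:mono} and (R1), its upper limit is at most
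$$C\Big(\ep+C_\ep\int\zeta\,d\mu^-\Big)^{1/p'}+C\Big(\int(1-\zeta)\,d\mu^+\Big)^{1/p}.$$
Since $\mu^+\perp\mu^-$, for each $\ep$ we can choose $\zeta$ so that both integrals are as small as we like.
\end{proof}

\begin{theorem}[Theorem B]\label{thm:ren}
For every finite signed measure $\mu$, the renormalized solution of \eqref{eq:plap} is unique.
\end{theorem}
\begin{proof}
Let $u,v$ be two solutions. Let $\eta(z)=\min(1,(2-z)_+)$ and $\eta_t=\eta(U/t)\,\eta(V/t)$. By Lemma \ref{lem:sand}, $\eta_t$ vanishes where $|u|\ge2t$ or $|v|\ge2t$. So $\varphi=\eta_t\,T_L(u-v)$ belongs to $W_0^{1,p}\cap L^\infty$, and \eqref{eq:ren} at level $3t$ gives
$$\int\A(\nabla u)\cdot\nabla\varphi=\int\varphi\,d\mu_0=\int\A(\nabla v)\cdot\nabla\varphi .$$
With $E_t'=\{t<V<2t,\ U<2t\}$, it follows that
$$\int_{\{|u-v|<L\}}\eta_t\,\M(\nabla u,\nabla v)\le\frac Lt\int|\A(\nabla u)-\A(\nabla v)|\,\big(\one_{E_t}|\nabla U|+\one_{E_t'}|\nabla V|\big).$$
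The term with $E_t$ tends to $0$ by Lemma \ref{lem:sand}, applied to $u$ and to $v$. The term with $E_t'$ tends to $0$ by the same lemma, applied to the solutions $-u$ and $-v$ with datum $-\mu$. Since $\eta_t\nearrow1$ and $L$ is arbitrary, $\nabla u=\nabla v$ almost everywhere. Lemma \ref{lem:grad} gives $u=v$.
\end{proof}

\end{document}
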